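\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbf{R}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\fS}{\mathfrak{S}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{\bf The parabolic Anderson model\\ beyond Dalang's condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The equation $\partial_tu=\sL u+\lambda u\dot w$ on the line, with $\dot w$ a space-time white noise and $\sL$ the generator of a symmetric L\'evy process, has a random-field solution under Dalang's condition. For $\sL=-(-\Delta)^{\alpha/2}$ this means $\alpha>1$. We construct renormalized solutions for a class of generators that violate the condition. The class contains the scaling-critical case $\alpha=1$ and the scaling-supercritical range $\alpha_*<\alpha<1$, where $\alpha_*\in(6/7,9/10)$ is the zero of an explicit integral.

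Within this class we find all limits of classical solutions. They are the heat flow, zero, and a one-parameter family of continuous Markov processes with values in the singular measures. The family does not depend on the approximation. When $\alpha<1$, one member is self-similar, and it is the scaling limit of the Anderson model at the intermittency threshold of Foondun and Khoshnevisan. The index $\alpha_*$ is sharp for the control of third moments.

\medskip\noindent{\it Keywords:} Stochastic heat equation, L\'evy processes, supercritical SPDEs, intermittency, stochastic heat flow, Efimov effect.

\medskip\noindent{\it AMS 2020 subject classification:} Primary 60H15; Secondary 60H17, 82B44.
\end{abstract}

\section{Introduction}

Let $\dot w$ be a white noise on $\R_+\times\R$, and let $\sL$ generate a symmetric L\'evy process $X$ with $\E\exp(i\xi X_t)=\exp(-t\Psi(\xi))$. This paper concerns the parabolic Anderson model
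\begin{equation}\label{heat}
\partial_tu(t,x)=(\sL u)(t,x)+\lambda u(t,x)\dot w(t,x),\qquad u(0,\cdot)=u_0,
\end{equation}
where $\lambda>0$ and $u_0\ge0$ is bounded and measurable. The It\^o theory of \eqref{heat} rests on Dalang's condition \cite{Dalang,FKN},
\begin{equation}\label{dalang}
\Upsilon(\beta):=\frac1{2\pi}\int_\R\frac{\d\xi}{\beta+2\Psi(\xi)}<\infty\qquad(\beta>0).
\end{equation}

Under \eqref{dalang}, Foondun and Khoshnevisan \cite{FK} proved that \eqref{heat} is well posed, even when $\lambda u$ is replaced by a Lipschitz function of $u$. For $u_0\equiv1$ they showed that the exponential growth rate of the second moment is the positive zero of
\begin{equation}\label{D}
D(\beta):=\lambda^{-2}-\Upsilon(\beta),
\end{equation}
and is $0$ if there is no such zero. Thus, when $\Upsilon(0)<\infty$, weak intermittency sets in at $\lambda^2=1/\Upsilon(0)$. They point out that their understanding of the equation ends where \eqref{dalang} fails. This leaves two questions. Can \eqref{heat} be solved when $\Upsilon\equiv\infty$? And what does the solution look like, on large scales, at the onset of intermittency? We will see that one object answers both.

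Scaling explains the difficulty. If $\Psi(\xi)=|\xi|^\alpha$, then $u(R^\alpha t,Rx)$ formally solves \eqref{heat} with $\lambda^2$ replaced by $R^{\alpha-1}\lambda^2$. For $\alpha>1$ the noise is weak on small scales. The case $\alpha=1$ is \emph{critical}. For $\alpha<1$ the noise grows as $R\downarrow0$, and the equation is \emph{supercritical}. Neither of the last two cases is within the scope of regularity structures \cite{Hairer}.

We approximate $\sL$ by generators that satisfy \eqref{dalang}, and choose $\lambda$ so that the function \eqref{D} converges, although both of its terms diverge. Our main theorem states that the solutions then converge in law, and that the limit depends only on $\sL$ and $D$. It covers the fractional Laplacian of every index $\alpha\in[9/10,1]$.

The closest earlier work concerns the Laplacian in the plane, which is critical. Bertini and Cancrini \cite{BC98} renormalized its second moment, and higher moments were treated in \cite{CSZ19,GQT}. Caravenna, Sun and Zygouras \cite{CSZ23} then constructed the \emph{critical 2d stochastic heat flow}, and Tsai \cite{Tsai} characterized it by four moments. See \cite{DHP} for universality, and \cite{BCT,CSZ25,CT,GT} for planar counterparts of the extinction, singularity and independence statements below. Polymers with Cauchy tails were studied below the critical window in \cite{CSZ17}.

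For the Laplacian in dimensions $d\ge3$, which is supercritical, weak noise gives a deterministic limit with Gaussian corrections \cite{GRZ,MSZ}. Lacoin \cite{Lacoin} raises the problem of finding a nontrivial limit near the transition. Mueller and Tribe \cite{MT} built a scale-invariant singular solution, but for a noise with long-range correlations. Physicists predict a non-Gaussian fixed point slightly beyond the critical dimension \cite{Lassig}, and have related the transition to the Efimov effect \cite{NN}. Corollary \ref{cor:fixed} constructs such a fixed point, with the index $\alpha$ in the role of the dimension. We know of no earlier construction of a universal non-Gaussian limit for a supercritical heat equation with white noise.

Like Tsai \cite{Tsai}, we compare two approximations by exchanging them on one short time interval after another. Two new estimates make this possible here. The first bounds the error of an exchange by a \emph{signed} third moment. The second shows that, on an interval of length $\tau$, this moment is $O(\tau^{1+\delta})$. It uses the three-body equation of Skorniakov and Ter-Martirosian \cite{STM}, and holds all the way down to the Efimov threshold.

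We treat only the linear coefficient $\lambda u$, and we regularize the generator while keeping the noise white. Convergence in law for $\alpha\le\alpha_*$ is not decided here.

The results are stated in \S\ref{sec:main}. We derive the necessary bounds in \S\ref{sec:apriori} and complete the proofs in \S\ref{sec:proofs}. Appendix \ref{sec:reg} establishes tightness in the space of continuous paths.

\section{Main results}\label{sec:main}

For $a>0$, let $\fS_a$ be the set of nonzero symmetric L\'evy exponents $\Psi$ such that $\Psi(\xi)/\xi^a$ is nondecreasing on $(0,\infty)$. It contains all mixtures of symmetric stable exponents with indices in $[a,2]$. We write $p_t$ for the density of $X_t$. For $4/5\le\alpha<1$ define
\begin{equation}\label{J}
J(\alpha):=\int_\R\left(\frac1{2|k|^\alpha}-\frac{1+2|k|^{\alpha/2-1}}{1+|k|^\alpha+|1+k|^\alpha}\right)\d k.
\end{equation}
Remark \ref{rem:J} shows that $J$ is strictly increasing and has a zero $\alpha_*\in(6/7,9/10)$.

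Under \eqref{dalang}, let $Z_{s,t}(x,y)$ be the solution of \eqref{heat} at $(t,y)$ that starts from $\delta_x$ at time $s<t$. We regard $Z_{s,t}$ as a random measure on $\R^2$, and write $Z_{s,t}(f,\varphi)$ for the integral of $f(x)\varphi(y)$. Spaces of measures carry the vague topology.

\begin{theorem}\label{th:main}
Let $a>\alpha_*$, and let $\Psi\in\fS_a$ have $\Upsilon\equiv\infty$. Suppose that $\Psi_n\in\fS_a$ satisfy \eqref{dalang}, that $\Psi_n\to\Psi$ pointwise, and that
\begin{equation}\label{g}
\lambda_n^{-2}-\Upsilon_n(1)\to g\in[-\infty,\infty].
\end{equation}
Then the fundamental solutions $\{Z^n_{s,t}\}_{s<t}$ for $(\Psi_n,\lambda_n)$ converge in finite-dimensional distributions. The law of the limit $Z$ depends only on $(\Psi,g)$, and:
\begin{enumerate}
\item If $g=\infty$, then $Z_{s,t}=p_{t-s}(y-x)\,\d x\,\d y$;
\item If $g=-\infty$, then $Z=0$;
\item If $g\in\R$, then $Z$ is random. The solutions $u_n(t,x)\,\d x$ of \eqref{heat} converge in law, as continuous measure-valued processes, to $u(t,\cdot):=Z_{0,t}(u_0,\cdot)$.
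\end{enumerate}
\end{theorem}

Every value of $g$ can be attained with $\Psi_n(\xi)=\Psi(\xi)+\xi^2/n$. Moreover, \eqref{g} holds along a subsequence whatever the $\lambda_n$ are. So the theorem lists all possible limits.

When $g$ is finite, the functions \eqref{D} converge to
\begin{equation}\label{Dren}
D(\beta)=g+\frac1{2\pi}\int_\R\left(\frac1{1+2\Psi(\xi)}-\frac1{\beta+2\Psi(\xi)}\right)\d\xi,
\end{equation}
which increases to $\infty$ with $\beta$. Let $\varphi_0$ be the standard normal density. For $u_0\equiv1$ we define Liapounov exponents through a local average:
\[
\bar\gamma(p):=\limsup_{t\to\infty}\frac1t\ln\E\left[u(t,\varphi_0)^p\right].
\]

\begin{theorem}\label{th:prop}
Let $g\in\R$. The limit in Theorem \ref{th:main} has the following properties.
\begin{enumerate}
\item The mean of $Z_{s,t}$ is $p_{t-s}(y-x)\,\d x\,\d y$, and the $Z_{s,t}$ over nonoverlapping intervals are independent. If $s<r<t$, $f$ is bounded and $\varphi\in C_c(\R)$, then
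\[
Z_{s,t}(f,\varphi)=\lim_{\epsilon\downarrow0}\iint Z_{s,r}(f,\d x)\,p_\epsilon(y-x)\,Z_{r+\epsilon,t}(\d y,\varphi)\quad\text{in }L^2(\P).
\]
In particular, $u$ is a Markov process.
\item If $u_0\equiv1$, $|\varphi|\le C\varphi_0$ and $D(\beta)>0$, then
\begin{equation}\label{var}
\int_0^\infty e^{-\beta t}\,\Var\,u(t,\varphi)\,\d t=\frac1{2\pi\beta D(\beta)}\int_\R\frac{|\hat\varphi(\xi)|^2}{\beta+2\Psi(\xi)}\,\d\xi.
\end{equation}
Furthermore, $\bar\gamma(2)=\inf\{\beta>0:D(\beta)>0\}$ and $\bar\gamma(3)<\infty$.
\item The pairs $(Z^n,\dot w)$ converge in law to an independent pair $(Z,\dot w)$.
\item For each $t>0$, $u(t,\cdot)$ is almost surely singular with respect to Lebesgue measure.
\end{enumerate}
\end{theorem}

Thus the formula of \cite{FK} for $\bar\gamma(2)$ survives the failure of \eqref{dalang}, although the solution ceases to be a function.

\begin{example}
If $\Psi(\xi)=|\xi|$, then $D(\beta)=g+(2\pi)^{-1}\ln\beta$ and $\bar\gamma(2)=e^{-2\pi g}$. If $\Psi(\xi)=|\xi|^\alpha$ with $\alpha_*<\alpha<1$, then
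\[
D(\beta)=\vartheta+\frac{\beta^{(1-\alpha)/\alpha}}{2^{1/\alpha}\alpha\,|\sin(\pi/\alpha)|},
\]
where $\vartheta:=D(0)$ ranges over $\R$ as $g$ does. We write $u^\vartheta$ for the corresponding limit with $u_0\equiv1$. It has $\bar\gamma(2)>0$ exactly when $\vartheta<0$.\qed
\end{example}

We can now describe the onset of intermittency for the transient example of \cite{FK}.

\begin{corollary}\label{cor:fixed}
Let $\Psi(\xi)=|\xi|^\alpha+|\xi|^\rho$ with $\alpha_*<\alpha<1<\rho\le2$. Let $u$ solve \eqref{heat} with $u_0\equiv1$ and $\lambda^{-2}=\Upsilon(0)+\vartheta R^{\alpha-1}$. Then $u(R^\alpha t,Rx)\,\d x$ converges in law to $u^\vartheta(t,\d x)$ as $R\to\infty$.

For every $R>0$, the process $R^{-1}u^\vartheta(R^\alpha t,R\,\cdot)$ has the law of $u^{R^{1-\alpha}\vartheta}$. In particular, the scaling limit at the threshold $\lambda^2=1/\Upsilon(0)$ is self-similar. It is nonnegative and random, and hence not Gaussian.
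\end{corollary}

Our last result explains the number $\alpha_*$. Below it, holding $\bar\gamma(2)$ fixed no longer controls $\bar\gamma(3)$. This is a form of the three-body collapse of \cite{Efimov,MF}.

\begin{proposition}\label{pr:efimov}
Let $4/5\le\alpha<\alpha_*$. Suppose that $\Psi_n\in\fS_\alpha$ satisfy \eqref{dalang}, that $\Psi_n(\xi)\to|\xi|^\alpha$, and that \eqref{g} holds with $g\in\R$. Then $\bar\gamma_n(2)$ stays bounded, while $\bar\gamma_n(3)\to\infty$.
\end{proposition}

\section{A priori bounds}\label{sec:apriori}

We first recall some standard facts about \eqref{heat} under \eqref{dalang}. They remain true if the pair $(\Psi,\lambda)$ changes at finitely many times. The $r$th Wiener chaos of $u(t,x)$ has second moment at most $\|u_0\|_\infty^2e^{\beta t}(\lambda^2\Upsilon(\beta))^r$ for every $\beta>0$. Convolve $\dot w$ in space with a smooth, even, compactly supported probability density. This contracts each chaos kernel. By hypercontractivity, the mollified solutions therefore converge to $u$ in every $L^p(\P)$ as the mollification is removed.

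The mollified solutions are given by the Feynman--Kac formula. The weight of a path is a normalized Gaussian exponential, and the exponents of any two paths have bounded, nonnegative covariance. In the limit, moments are expressed through collision local times, as in \cite{BC95}. The law of $Z_{s,t}$ is unchanged when its two variables are exchanged.

Our first lemma applies to any such Feynman--Kac integral. Its proof uses Kahane's interpolation \cite{Kahane}.

\begin{lemma}\label{lem:exchange}
Let $\pi$ be a finite measure, and let $G$ be a centered Gaussian field with bounded covariance $L(x,y)\ge0$. Put $Y=\int e^{G(x)-L(x,x)/2}\pi(\d x)$, $M=\E Y$, $V=\Var\,Y$ and $m_3=\E(Y-M)^3$. Then
\[
\left|\E e^{-Y}-e^{-M}\left(1+\tfrac12V\right)\right|\le\tfrac16m_3.
\]
\end{lemma}

\begin{proof}
Assume $M>0$. Write $L_{ij}=L(x_i,x_j)$, and integrate the $x_i$ against $\pi$. Define $Y_r$ like $Y$, but from $\sqrt r\,G$. For $F(y)=e^{-y}$ or $y^3$, Gaussian integration by parts and the Cameron--Martin formula give
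\begin{equation}\label{interp}
\E F(Y)-F(M)=\frac12\int_0^1\!\d r\iint L_{12}e^{rL_{12}}\,\E F''(Y_r^{12}).
\end{equation}
Here $Y_r^{12}$ is $Y_r$ with the weight of $x_3$ multiplied by $e^{r(L_{13}+L_{23})}$. Thus $Y_r^{12}\ge Y_r$, and $\Delta:=\E Y_r^{12}-M\ge0$. Because $\int_0^1\d r\iint L_{12}e^{rL_{12}}=V$, the choice $F(y)=y^3$ yields
\[
m_3=3\int_0^1\!\d r\iint L_{12}e^{rL_{12}}\Delta.
\]
Taylor's formula shows that $e^{-y}\le e^{-M}(1-y+M)+(y-M)^2/M$ for $y\ge0$. Together with Jensen's inequality, this gives
\[
e^{-M}-\Delta\le\E e^{-Y_r^{12}}\le\E e^{-Y_r}\le e^{-M}+V/M.
\]
By \eqref{interp}, the difference in the lemma lies between $-m_3/6$ and $V^2/(2M)$. Finally, with $A_{ij}=e^{L_{ij}}-1\ge0$, the Cauchy--Schwarz inequality gives
\[
m_3=\iiint(3A_{12}A_{13}+A_{12}A_{13}A_{23})\ge3V^2/M.\qedhere
\]
\end{proof}

We turn to third moments. The next lemma says that the stable exponent is the worst case in $\fS_a$. Given $\theta\in[1/2,5/8]$ and $q\in[2,9/4]$, put
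\[
J_{\theta,q}(\Psi):=\int_\R\left(\frac1{2\Psi(k)}-\frac{1+q|k|^{-\theta}}{1+\Psi(k)+\Psi(1+k)}\right)\d k.
\]

\begin{lemma}\label{lem:compare}
Let $4/5\le a<1$. Let $\Psi$ be any even function such that $\Psi(1)=1$ and $\Psi(x)/x^a$ is positive and nondecreasing on $(0,\infty)$. Then
\[
J_{\theta,q}(\Psi)\ge J_{\theta,q}(|\cdot|^a)+\frac1{10}\int_0^1\left(\frac1{\Psi(x)}-\frac1{x^a}\right)\d x.
\]
\end{lemma}

\begin{proof}
Set $N_\pm=1+\frac q2(x^{-\theta}+(1\pm x)^{-\theta})$ and $H_\pm=1+\Psi(x)+\Psi(1\pm x)$. We symmetrize under $k\mapsto-1-k$. Since $1/\Psi$ vanishes at infinity, unit shifts produce no boundary terms, and
\begin{align*}
J_{\theta,q}(\Psi)&=\int_1^\infty\left(\frac1{2\Psi(x)}+\frac1{2\Psi(1+x)}-\frac{2N_+}{H_+}\right)\d x\\
&\quad+\int_0^1\left(\frac1{\Psi(x)}+\frac1{2\Psi(1+x)}-\frac{2N_+}{H_+}-\frac{N_-}{H_-}\right)\d x.
\end{align*}
Write $y=\Psi(x)$, $z=\Psi(1+x)$, $y_0=x^a$ and $z_0=(1+x)^a$.

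Let $x\ge1$. Then $z/y\ge z_0/y_0\ge1$ and $S:=y+z\ge S_0:=y_0+z_0$. So the first integrand is at least $2b/S-2N_+/(1+S)$, where $b=S_0^2/(4y_0z_0)$. This expression increases for $S\ge S_0$, because $y_0\le z_0\le1+y_0$ implies
\[
b\left(1+\frac1{S_0}\right)^2=\frac{(1+y_0+z_0)^2}{4y_0z_0}\le\frac{(1+2y_0)^2}{4y_0^2}\le1+\frac5{4x^a}\le N_+.
\]
Hence the first integrand is at least its value for $|\cdot|^a$.

Let $x<1$. Then $H_+\le3z$ and $N_+\ge9/4$, so the second integrand increases with $z$. We may therefore replace $z$ by $z_0$. Write $1/\Psi(x)=x^{-a}(1+v(x))$, where $v\ge0$ is nonincreasing. The functions $1/H_\pm$ are concave in $(1/\Psi(x),1/\Psi(1-x))$, and $H_\pm\ge2$ when $v=0$. Bound them by their tangents at $v=0$, and use the symmetry $x\mapsto1-x$ in the last term. We find that the second integral exceeds its value for $|\cdot|^a$ by at least
\[
\int_0^1\left(x^{-a}-\tfrac12x^a(N_++N_-)\right)v(x)\,\d x.
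\]
Now $v$ is a mixture of indicators of intervals $(0,r)$ with $r\le1$, and
\[
\int_0^r\tfrac12x^a(N_++N_-)\,\d x\le\frac r2\left[2+\frac q2\left(3+\frac1{1-\theta}\right)\right]\le\frac{9r}2\le\frac9{10}\int_0^rx^{-a}\,\d x.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:J}
Let $e(k)$ be the second denominator in \eqref{J}. The substitution $k\mapsto1/k$ gives
\[
\int_\R\frac{|k|^{-\theta}}{e(k)}\,\d k=\int_{-1}^1\frac{|k|^{-\theta}+|k|^{\theta+\alpha-2}}{e(k)}\,\d k,
\]
which is smallest at $\theta=1-\alpha/2$. For $\alpha<\alpha'$, Lemma \ref{lem:compare} therefore yields $J(\alpha')\ge J_{1-\alpha/2,2}(|\cdot|^{\alpha'})>J(\alpha)$. Also, $2(1\vee|k|^\alpha)\le e(k)\le2+2|k|^\alpha$, whence
\[
\frac\alpha{1-\alpha}-\frac8\alpha<J(\alpha)<\frac\pi\alpha\left(\frac1{|\sin(\pi/\alpha)|}-2\right).
\]
Thus $J(6/7)<0<J(9/10)$.\qed
\end{remark}

The classes $\fS_a$ decrease in $a$, so from now on we fix $a\in(\alpha_*,1)$. Since $\sqrt\Psi$ is subadditive, every $\Psi\in\fS_a$ satisfies
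\begin{equation}\label{scaling}
r^a\Psi(\xi)\le\Psi(r\xi)\le4r^2\Psi(\xi)\qquad(r\ge1).
\end{equation}
Passing from $u(t,x)$ to $u(t/\beta,x/\kappa)$ has the effect
\begin{equation}\label{units}
\Psi\mapsto\beta^{-1}\Psi(\kappa\,\cdot),\qquad\lambda^2\mapsto\kappa\lambda^2/\beta,\qquad D\mapsto(\beta/\kappa)D(\beta\,\cdot).
\end{equation}

We call a pair $(\Psi,\lambda)$ \emph{normalized} if $\Psi\in\fS_a$ satisfies \eqref{dalang}, $\frac12\le\Psi(1)\le2$, and $D(1)\ge0$. All constants $c,C>0$ below are uniform over normalized pairs. If $\Psi(\kappa)=\beta\ge2$, then $1\le\kappa\le(2\beta)^{1/a}$, and integration over $|\xi|\le\kappa$ gives
\begin{equation}\label{Dlower}
D(\beta)\ge D(\beta)-D(\beta/2)\ge c\kappa/\beta.
\end{equation}
In particular, $D(2)\ge c$. By \eqref{scaling}, the normalized exponents are relatively compact for locally uniform convergence. If $\Psi_n\to\Psi$ and $t_n\to t>0$, then Fourier inversion and Scheff\'e's lemma show that $p^n_{t_n}\to p_t$ uniformly and in $L^1\cap L^2$.

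For $\bk=(k_1,k_2,k_3)=(\xi,k,-\xi-k)$ put $H=H(\xi,k):=\sum_i\Psi(k_i)$. For a nonnegative function or measure $\phi$ on $\R$, define
\begin{gather*}
D_\beta(\xi):=\lambda^{-2}-\frac1{2\pi}\int\frac{\d k}{\beta+H(\xi,k)},\qquad
K_\beta\phi(\xi):=\frac1{2\pi}\int\frac{\phi(\d k)}{\beta+H(\xi,k)},
\end{gather*}
and $\sA_\beta\phi:=2K_\beta\phi/D_\beta$. Convexity of $x\mapsto1/x$ shows that $D_\beta(\xi)\ge D(\beta)$. The next lemma says that $\sA_\beta$ is a contraction in a weighted supremum norm.

\begin{lemma}\label{lem:contract}
There exist $\theta\in(1-a/2,5/8]$, $\xi_0\ge1$, $\beta_0\ge2$ and $q>2$ with the following property. For $h(\xi):=(\xi_0\vee|\xi|)^{-\theta}$, every normalized pair and every $\beta\ge\beta_0$,
\[
\sA_\beta h\le(2/q)h\qquad\text{and}\qquad\sA_\beta\delta_0\le C\sA_\beta h.
\]
\end{lemma}

\begin{proof}
Since $J(a)>0$, we can choose $\theta>1-a/2$ and $q>2$ with $j:=J_{\theta,q}(|\cdot|^a)>0$. We claim that there is $\epsilon>0$ such that
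\begin{equation}\label{Jeps}
\int_\R\left(\frac1{\epsilon+2\Psi(k)}-\frac{1+q|k|^{-\theta}}{1+\Psi(k)+\Psi(1+k)}\right)\d k\ge0
\end{equation}
whenever $\Psi\in\fS_a$ and $\Psi(1)=1$. Replace $\Psi(k)$ on $|k|\le\eta$ by the larger value $\Psi(\eta)|k/\eta|^a$. This decreases the first term, and changes the integral of the second by $O(\eta^{1-\theta})$. Lemma \ref{lem:compare} applies to the new function, which is at least $\eta^2|k|^a/4$ by \eqref{scaling}. Hence the integral in \eqref{Jeps} is at least $j-C\eta^{1-\theta}-o(1)$ as $\epsilon\downarrow0$, uniformly in $\Psi$. This proves the claim.

Choose $\xi_0$ so that $\Psi(\xi_0)\ge1/\epsilon$ for all normalized pairs. For $|\xi|\ge\xi_0$, apply \eqref{Jeps} to $\Psi(\xi\,\cdot)/\Psi(\xi)$. Because $\lambda^{-2}\ge\Upsilon(1)\ge\Upsilon(\epsilon\Psi(\xi))$, we obtain $D_\beta(\xi)h(\xi)\ge qK_\beta h(\xi)$. For $|\xi|\le\xi_0$ the same holds once $\beta$ is large. Indeed, $D_\beta\ge c$, and $K_\beta h\le\int h/(\beta+\Psi)\to0$ because $\theta+a>1$.

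The last assertion holds because $\beta+H(\xi,k)\le4(\beta+H(\xi,0))$ for $|k|\le1$.
\end{proof}

Let $\mathbf X$ consist of three independent copies of $X$. Let $\ell^i_t$ be $\lambda^2$ times the collision local time of the two copies other than the $i$th. Define
\begin{align*}
\sQ_t\Phi(\mathbf x)&:=\E_{\mathbf x}\left[e^{\ell^1_t+\ell^2_t+\ell^3_t}\Phi(\mathbf X_t)\right],\\
\sC_t\Phi(\mathbf x)&:=\E_{\mathbf x}\Big[\Big(e^{\ell^1_t+\ell^2_t+\ell^3_t}-\sum_ie^{\ell^i_t}+2\Big)\Phi(\mathbf X_t)\Big].
\end{align*}
Their kernels are the third moment and the third central moment of $Z_{0,t}$. If we expand the exponential, then $\sQ_t$ becomes a sum over time-ordered words in the letters $1,2,3$, and $\sC_t$ is the sum over the words with at least two different letters. Consequently, as kernels,
\begin{equation}\label{CQ}
0\le\sC_t\sQ_r\le\sC_{t+r}.
\end{equation}
We write $\tilde\sQ_\beta$ and $\tilde\sC_\beta$ for the Laplace transforms in $t$.

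Consider symmetric functions on $\R^3$ that are invariant under common translations. Both operators are symmetric for the pairing $\langle\Phi,\Phi'\rangle:=\iint(\Phi\Phi')(x_1,x_2,0)\,\d x_1\d x_2$. The Fourier transform of such a function lives on the plane $k_1+k_2+k_3=0$. Suppose that $\Phi,\Phi'$ and their transforms are nonnegative, and define the measure
\[
F_\beta\Phi(\d\xi):=\frac1{2\pi}\int_{k\in\R}\frac{\hat\Phi(\d\xi,\d k)}{\beta+H(\xi,k)}.
\]
The free resolvent is multiplication by $1/(\beta+H)$. A letter $i$ acts as $\lambda^2/2\pi$ times integration over the line on which $k_i$ is fixed. A maximal run of that letter sums geometrically to the factor $1/D_\beta(k_i)$. Hence
\begin{gather}
(\tilde\sQ_\beta\Phi)^\wedge=\frac{\hat\Phi+\sum_i\phi(k_i)}{\beta+H},\qquad\phi:=\sum_{r\ge0}\sA_\beta^r\Big(\frac{F_\beta\Phi}{D_\beta}\Big),\label{Qhat}\\
\langle\Phi',\tilde\sC_\beta\Phi\rangle=\frac3{2\pi}\sum_{r\ge1}\int\sA_\beta^r\Big(\frac{F_\beta\Phi}{D_\beta}\Big)\,\d(F_\beta\Phi').\label{Chat}
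\end{gather}
This is the expansion of \cite{STM}; compare \cite{GQT}. Each term is nonnegative in both physical and Fourier variables, so Tonelli's theorem justifies the rearrangements whenever $D(\beta)>0$.

Let $\Gamma_0:=1$, $\Gamma_1(\mathbf x):=\int\prod_i\varphi_0(x_i+z)\,\d z$, and $\Phi_i:=\tilde\sQ_{\beta_0}\Gamma_i$. Put
\[
\delta:=1-(2-2\theta)/a\in(0,1).
\]

\begin{lemma}\label{lem:three}
Take two normalized pairs, and mark the objects of the second by primes. Let $i,j\in\{0,1\}$.
\begin{enumerate}
\item[(a)] $\sQ_t\Gamma_i\le Ce^{\beta_0t}\Phi_i$ and $\langle\Phi_0,\Phi_1'\rangle\le C$.
\item[(b)] If $\Psi(\kappa)=\beta\ge2\beta_0$ and $\Psi'\ge\Psi/2$ on $[1,\kappa]$, then $\langle\Phi_j',\tilde\sC_\beta\Phi_i\rangle\le C\beta^{-2-\delta}$.
\item[(c)] $\langle1,\sC_11\rangle\le C/D(2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega:=\delta_0+h(\xi)\,\d\xi$. On the plane, let $\Omega:=\delta_{\mathbf0}+\sum_i\omega(k_i)$, where $\omega(k_1)$ means $\omega(\d k_1)\,\d k_2$, and similarly for the others. With $|\bk|=\max|k_i|$,
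\begin{equation}\label{Omega}
\Omega\{|\bk|\le R\}\le CR^{2-\theta}\quad(R\ge1),\qquad\text{and}\qquad2-\theta<2a.
\end{equation}
We have $F_{\beta_0}\Gamma_0\le C\delta_0$ and $F_{\beta_0}\Gamma_1\le Ch$. So \eqref{Qhat} and Lemma \ref{lem:contract} give
\begin{equation}\label{Phihat}
\hat\Phi_i\le\frac{C\,\Omega}{\beta_0+H},\qquad\hat\Phi_1\le\frac C{\beta_0+H}.
\end{equation}

(a) The second bound follows from \eqref{Omega}, \eqref{Phihat} and Parseval's identity. Since $X$ is symmetric,
\begin{equation}\label{gauss}
p_t*\varphi_0\ge\E\big(e^{-X_t^2/2}\big)\,\varphi_0\ge c_T\,\varphi_0\qquad(t\le T).
\end{equation}
Therefore $\Gamma_i\le C\Phi_i$. The first bound follows because $\sQ_t\Phi_i\le e^{\beta_0t}\Phi_i$.

(b) We first show that
\begin{equation}\label{F}
\frac1{2\pi}\int_{k\in\R}\frac{\Omega(\d\xi,\d k)}{(\beta_0+H)(\beta+H)}\le\frac C\beta\,D_\beta(\xi)\,\omega(\d\xi).
\end{equation}
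The atom $\delta_{\mathbf0}$ contributes at most $C\delta_0/\beta$. By partial fractions, $\omega(k_1)$ contributes $(D_\beta-D_{\beta_0})\,\omega/(\beta-\beta_0)$. The other two parts contribute at most $2K_{\beta_0}\omega/\beta\le CD_{\beta_0}h/\beta$. This proves \eqref{F}.

Thus $F_\beta\Phi_i/D_\beta\le C\omega/\beta$. Lemma \ref{lem:contract} gives $\sum_{r\ge1}\sA_\beta^r\omega\le C\sA_\beta h$, and so by \eqref{Chat} and \eqref{Phihat},
\begin{equation}\label{I}
\langle\Phi_j',\tilde\sC_\beta\Phi_i\rangle\le\frac C\beta\int\frac{\sA_\beta h(k_1)}{(\beta_0+H')(\beta+H)}\,\Omega(\d\bk).
\end{equation}
By \eqref{scaling}, $K_\beta h\le\int|k|^{-\theta}(\beta+\Psi(k))^{-1}\d k\le C\kappa^{1-\theta}/\beta$. With \eqref{Dlower}, this also gives $\sA_\beta h\le C\kappa^{-\theta}$.

On $|\bk|\le\kappa$ we have $\beta_0+H'\ge c(\beta_0+H)$. By \eqref{F}, this region contributes to the integral in \eqref{I} at most
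\[
\frac C\beta\int_{|\xi|\le\kappa}K_\beta h\,\d\omega\le C\beta^{-2}\kappa^{2-2\theta}.
\]
On $|\bk|>\kappa$, both $H$ and $H'$ are at least $\frac12\beta(|\bk|/\kappa)^a$. Summing over dyadic shells with \eqref{Omega}, we get the same bound. Since $\kappa\le(2\beta)^{1/a}$, part (b) follows.

(c) We have $F_{\beta_0}1/D_{\beta_0}\le C\delta_0/D(2)$. Hence $\langle1,\tilde\sC_{\beta_0}1\rangle\le C/D(2)$, by \eqref{Chat} and Lemma \ref{lem:contract}. It remains to note that $\langle1,\sC_t1\rangle$ increases with $t$.
\end{proof}

Second moments are governed by the space-time renewal measure
\[
U:=\sum_{j\ge0}\lambda^{2j+2}\left(p_r(z)^2\,\d r\,\d z\right)^{*j}.
\]
Let $\bar U(t):=U([0,t]\times\R)$. This equals $\lambda^2\E[u(t,x)^2]$ when $u_0\equiv1$. Define also the norm
\[
\sN(\psi)^2:=\|\psi\|_1^2+\int\frac{|\hat\psi(k)|^2}{1+|k|^a}\,\d k.
\]
For $r\le1$ we have $\sN(p_r)^2\le Cr^{-(1-a)/a}\le Cr^{-1/4}$.

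\begin{lemma}\label{lem:two}
The following hold for normalized pairs.
\begin{enumerate}
\item[(a)] $\bar U(t)\le e^{2t}/D(2)$ and $\bar U(1/4)\ge c/D(2)$.
\item[(b)] For $t\le T$,
\[
\sup_x\E|(\psi*u(t))(x)|^2\le C_T\|u_0\|_\infty^2\sN(\psi)^2,\quad\E\|\psi*u(t)\|_2^2\le C_T\|u_0\|_2^2\sN(\psi)^2.
\]
\item[(c)] If $\Psi_n$ converges and $D_n(1)$ has a finite limit, then the finite measures $e^{-3r}U_n(\d r,\d z)$ converge weakly.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\beta\ge2$, the reciprocal of $\int e^{-\beta r+i\xi z}\,\d U$ is
\begin{equation}\label{Uhat}
D(1)+\frac1{2\pi}\int\left(\frac1{1+2\Psi(k)}-\frac1{\beta+\Psi(k)+\Psi(k+\xi)}\right)\d k.
\end{equation}
This is at least $D(\beta)$, with equality at $\xi=0$. The upper bound in (a) follows. Next,
\[
1/D(\beta)\le\bar U(1/4)+e^{-(\beta-2)/4}/D(2),\qquad D(\beta)\le D(2)+C\beta\le C\beta D(2).
\]
A large fixed $\beta$ gives the lower bound.

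The chaos expansion shows that $\lambda^2\E[u(t,x)^2]\le\bar U(t)\|u_0\|_\infty^2$ and $\lambda^2\E\|u(t)\|_2^2\le\bar U(t)\|u_0\|_2^2$. Now (b) follows from the mild form of \eqref{heat} and the It\^o isometry, since $\int_0^T\|p_r*\psi\|_2^2\,\d r\le C_T\sN(\psi)^2$.

For large $|k|$, the integrand in \eqref{Uhat} is at most $C\beta|k|^{-2a}+|1/\Psi(k)-1/\Psi(k+\xi)|$ in absolute value. Since $\Psi$ is monotone on each half-line, the integral over $|k|>R$ is $O(\beta R^{1-2a}+|\xi|R^{-a})$. Hence \eqref{Uhat} converges along the sequence, locally uniformly in $(\beta,\xi)$. The continuity theorem gives (c).
\end{proof}

We now apply these bounds to one short time interval. Fix finitely many times $0\le s_j<t_j\le T$, bounded functions $f_j\ge0$, and bounded, compactly supported functions $\varphi_j\ge0$. Constants may depend on these data. Put
\begin{equation}\label{Y}
Y:=\sum_jZ_{s_j,t_j}(f_j,\varphi_j).
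\end{equation}
Let $I=[t,t+\tau]\subset[0,T]$ contain none of the $s_j,t_j$ in its interior. We run \eqref{heat} with one normalized pair before $I$, another after $I$, and either of the two on $I$. Let $M$ and $V$ be the conditional mean and variance of $Y$ given the noise outside $I$.

\begin{lemma}\label{lem:block}
Suppose that $\tau\le1/(2\beta_0)$, and that the two exponents are within a factor $2$ of each other on $[1,(2/\tau)^{1/a}]$. Then $\E Y^3\le C$, $\E V\le C\tau^{1/2}$, and
\begin{align}
\left|\E e^{-Y}-\E\left[e^{-M}(1+\tfrac12V)\right]\right|&\le C\tau^{1+\delta},\label{block1}\\
\E\left[e^{-M}\big((Y-M)^4\wedge1\big)\right]&\le C\tau^{1+\delta}.\label{block2}
\end{align}
\end{lemma}

\begin{proof}
Mark the later pair by primes. The third moment of each term in \eqref{Y} is at most $C\langle\sQ_r\Gamma_0,\sQ'_{r'}\Gamma_1\rangle$ for some $r,r'\le T$. Lemma \ref{lem:three}(a) therefore gives $\E Y^3\le C$.

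Only the indices $j$ with $I\subset[s_j,t_j]$ contribute to $Y-M$. For these, let $\mu_j$ be the solution at time $t$ started from $f_j$ at time $s_j$. Let $\nu_j$ be the backward solution at time $t+\tau$ started from $\varphi_j$ at time $t_j$. The families $(\mu_j)$ and $(\nu_j)$ are independent, and the $j$th term of \eqref{Y} is $Z_{t,t+\tau}(\mu_j,\nu_j)$. The chaos expansion on $I$ gives
\begin{equation}\label{V}
V=\int\Theta\,\d U,\qquad\Theta(r,z):=\int_0^{(\tau-r)^+}\big\|B\big(p_s,\,p_{\tau-r-s}(\cdot+z)\big)\big\|_2^2\,\d s.
\end{equation}
Here $B(\psi,\chi):=\sum_j(\psi*\mu_j)(\chi*\nu_j)$, while $U$ and $p$ belong to the pair used on $I$. By Lemma \ref{lem:two}(b),
\begin{equation}\label{B}
\E\|B(\psi,\chi)\|_2^2\le C\sN(\psi)^2\sN(\chi)^2.
\end{equation}
So the integrand in $\Theta$ has mean at most $Cs^{-1/4}(\tau-r-s)^{-1/4}$, and $\E V\le C\tau^{1/2}$.

Put $r=t+1$ and $r'=T+1-t-\tau$. Counting collisions over a longer period only increases a moment. Together with \eqref{gauss}, this shows that every mixed three-point function of the $\mu_j$ is at most $C\sQ_r1$, and every one of the $\nu_j$ is at most $C\sQ'_{r'}\varphi_0^{\otimes3}$. Suppose that the later pair is used on $I$. Integrate out the common translation, and apply \eqref{CQ} and Lemma \ref{lem:three}:
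\begin{align*}
\E(Y-M)^3&\le C\langle\sQ_r\Gamma_0,\sC'_\tau\sQ'_{r'}\Gamma_1\rangle
\le\frac C\tau\int_0^\tau\langle\sQ_r\Gamma_0,\sC'_{\tau+s}\sQ'_{r'-s}\Gamma_1\rangle\,\d s\\
&\le\frac C\tau\langle\Phi_0,\tilde\sC'_{1/\tau}\Phi_1'\rangle\le C\tau^{1+\delta}.
\end{align*}
If the earlier pair is used on $I$, we exchange the two sides of the pairing.

With mollified noise, Lemma \ref{lem:exchange} applies conditionally on the noise outside $I$. The terms of $Y$ that do not involve $I$ correspond to an atom of $\pi$ at which $G=0$. Take expectations and remove the mollification. This bounds the left side of \eqref{block1} by $\frac16\E(Y-M)^3$. It also gives $\E[e^{-M}\chi(Y-M)]\le\frac13\E(Y-M)^3$, where
\[
\chi(x):=e^{-x}-1+x-\tfrac12x^2+\tfrac16x^3\ge c\,(x^4\wedge1).
\]
This proves \eqref{block2}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Fatou's lemma shows that $\Upsilon_n(1)\to\infty$, so $\lambda_n\to0$ when $g$ is finite. If $g>-\infty$, choose $\beta$ with $D(\beta)>0$, and $\kappa$ with $\Psi(\kappa)=\beta$. After the change of units \eqref{units}, we may assume that $(\Psi_n,\lambda_n)$ is normalized for all large $n$.

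\begin{proof}[Proof of Theorem \ref{th:main}]
\emph{The case $g\in\R$.} Let $Y_n$ be the variable \eqref{Y} for the $n$th pair. We show that $\E e^{-Y_n}$ is a Cauchy sequence. Partition $[0,T]$ into intervals of length at most $\tau_0\le1/(2\beta_0)$, with all $s_j,t_j$ among the endpoints. Pass from $Y_n$ to $Y_m$ by replacing the $n$th pair with the $m$th on one interval after another, from left to right.

Consider one such interval $I$. The two variables to be compared have the same $\mu_j$ and $\nu_j$. Let $M_n,V_n,\Theta_n$ refer to the one that uses the $n$th pair on $I$, and $M_m,V_m,\Theta_m$ to the other. Lemma \ref{lem:block} applies to both when $m$ and $n$ are large. As $m,n\to\infty$,
\[
\E|M_n-M_m|\le C\|p_\tau^n-p_\tau^m\|_1\to0.
\]

Next we show that $\E|V_n-V_m|\to0$. In \eqref{V}, the values of $s$ within $\eta$ of either endpoint contribute $O(\eta^{1/2})$ to $\E\Theta$. For the other values, the heat kernels converge in $L^1\cap L^2$, and are equicontinuous in time and under translations. By \eqref{B}, it follows that $\sup_{r,z}\E|\Theta_n-\Theta_m|\to0$. It also follows that the maps $(r,z)\mapsto\Theta_m(r,z)\in L^1(\P)$ are bounded and equicontinuous, uniformly in $m$ and $n$. Now
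\[
\E\left|\int\Theta_m\,\d(U_n-U_m)\right|=\sup_{|\zeta|\le1}\int\E[\zeta\Theta_m]\,\d(U_n-U_m),
\]
where the supremum is over random variables $\zeta$. This tends to $0$ by Lemma \ref{lem:two}(c), because weak convergence is uniform over bounded equicontinuous families. Hence $\E|V_n-V_m|\to0$.

The variables $V_n$ and $V_m$ are bounded in $L^{3/2}(\P)$, since $\E Y^3\le C$. Therefore
\[
\E\left[e^{-M_n}(1+\tfrac12V_n)-e^{-M_m}(1+\tfrac12V_m)\right]\to0.
\]
Apply \eqref{block1} and sum over the partition to obtain
\[
\limsup_{m,n\to\infty}\left|\E e^{-Y_n}-\E e^{-Y_m}\right|\le CT\tau_0^\delta.
\]
As $\tau_0$ is arbitrary, $\E e^{-Y_n}$ converges.

The measures $Z^n_{s,t}$ are tight, because their means converge. Sums of nonnegative products $f\otimes\varphi$ approximate every nonnegative function in $C_c(\R^2)$ uniformly, with supports in a fixed compact set. So the Laplace transforms just considered determine the finite-dimensional distributions, and these converge. Two sequences with the same $(\Psi,g)$ can be interlaced into one, and therefore have the same limit.

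First moments allow us to approximate $u_0$ by functions in $C_c(\R)$. Hence $u_n$ converges to $Z_{0,t}(u_0,\cdot)$ in finite-dimensional distributions. Lemma \ref{lem:tight} upgrades this to convergence of processes. The limit is random by \eqref{var}, which is proved below.

\emph{The case $g=\infty$.} By Lemma \ref{lem:two}(a),
\[
\Var\,Z^n_{0,t}(f,\varphi)\le t\,\bar U_n(t)\|f\|_\infty^2\|\varphi\|_2^2\to0.
\]

\emph{The case $g=-\infty$.} Following Clark and Tsai \cite{CT}, we regard the solution as a multiplicative chaos built on a solution with weaker noise. Let $f\in C_c(\R)$ be a probability density. It suffices to show that $Y:=Z^n_{0,t}(f,1)\to0$ in probability.

Fix an integer $N$, and change units so that $t=N$ and $\Psi(1)=1$. We still have $D_n(1)\to-\infty$. Define $\lambda_-$ and $\lambda_+$ by $\lambda_-^{-2}=\Upsilon_n(1)+1$ and $\lambda_+^{-2}=\Upsilon_n(1)$. For large $n$ both pairs $(\Psi_n,\lambda_\pm)$ are normalized, and
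\[
\lambda_+^2-\lambda_-^2\ge\lambda_-^4,\qquad\lambda_n^2-\lambda_-^2=A_n^2\lambda_-^4\quad\text{with }A_n\to\infty.
\]
Write $\lambda_n\dot w=\lambda_-\dot w_0+A_n\lambda_-^2\dot w_1$, with independent white noises. We work with a mollifier $\psi$ supported in $[-1,1]$, and remove it for each fixed $n$ at the end.

For $1\le i\le N$, let $\pi_i$ be the Feynman--Kac measure on paths over $[i-1,i]$ for the noise $\lambda_-\dot w_0$, started from Lebesgue measure. For $s$ in that interval and a path $X$, put
\[
\varrho(s,x):=\lambda_-^2\int\psi(x-X'_s)\,\pi_i(\d X'),\qquad a_i:=\lambda_-^2\int_{i-1}^i(\psi*\varrho)(s,X_s)\,\d s.
\]
Start $X$ from $f$. Let $\tilde\P$ be the joint law of $(X,\dot w_0)$, weighted by the Feynman--Kac exponential of $\lambda_-\dot w_0$ along $X$. By translation invariance, the $a_i$ are independent and identically distributed under $\tilde\P$. In the limit of no mollification,
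\[
\tilde\E a_1=\int_0^1\E[\varrho(s,0)^2]\,\d s=\int_0^1\bar U(s)\bar U(1-s)\,\d s\in[c,C],
\]
by Lemma \ref{lem:two}(a) for $(\Psi_n,\lambda_-)$.

Next, $\tilde\E a_1^2$ is the mean of $\lambda_-^8L_{12}L_{13}\exp(\lambda_-^2(L_{12}+L_{13}+L_{23}))$, integrated over the starting points of the second and third paths. Here the $L_{ij}$ are collision local times up to time $1$. Since $\lambda_-^4Le^{\lambda_-^2L}\le e^{\lambda_+^2L}-1$, this is at most $\langle1,\sC_11\rangle$ for $(\Psi_n,\lambda_+)$, which is at most $C$. By the Paley--Zygmund inequality, $\tilde\P\{a_i>c\}\ge c$, with $c$ independent of $n$ and $N$.

Now shift $\dot w_1$ by $-\eta\varrho\mathbf 1_{\{|x|\le R+1\}}$. Conditionally on $\dot w_0$ this is a Cameron--Martin shift, so it changes the law of $Y$ by at most $C\eta\sqrt{N(R+1)}$ in total variation. It decreases the weight of every path, and multiplies that of a path in $[-R,R]$ by $\exp(-\eta A_n\sum a_i)$. Bounding the shifted variable by its mean, we get
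\[
\E(Y\wedge1)\le C\eta\sqrt{N(R+1)}+\P\Big\{\sup_{s\le N}|X_s|>R\Big\}+(1-c)^N+e^{-c\eta A_n}.
\]
Let $n\to\infty$, then $\eta\downarrow0$, then $R\to\infty$, and finally $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:prop}]
(1) Independence passes to the limit. So do first and second moments, because third moments are bounded. By linearity, assume $f,\varphi\ge0$. Apply Lemma \ref{lem:block} to $Y=Z^n_{s,t}(f,\varphi)$ and $I=[r,r+\epsilon]$. Then $M$ is the double integral in the statement, formed for the $n$th pair, and $\E(Y-M)^2\le C\epsilon^{1/2}$. The pair $(Y,M)$ converges in law to its counterpart for $Z$. Indeed, $p^n_\epsilon\to p_\epsilon$ uniformly, and restricting $x,y$ to a large interval changes $M$ little in $L^1(\P)$. Fatou's lemma gives the composition rule. For $s=0$, the rule expresses $u(t)$ through $u(r)$ and variables that are independent of the past, which is the Markov property.

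(2) We have $\Var\,u_n(t,\varphi)=\int_0^t\bar U_n(t-s)\|p_s^n*\varphi\|_2^2\,\d s$. This increases with $t$, and its Laplace transform is \eqref{var} for the $n$th pair. Lemma \ref{lem:three}(a) gives $\E[u_n(t,\varphi_0)^3]\le Ce^{\beta_0t}$. Hence the variances converge and $\bar\gamma(3)<\infty$.

If $D(\beta)>0$, choose $\beta'<\beta$ with $D(\beta')>0$. By monotonicity the variances are at most $Ce^{\beta't}$ for all large $n$, so \eqref{var} follows by dominated convergence. The right side of \eqref{var} is finite when $D(\beta)>0$, and diverges as $\beta$ decreases to a positive zero of $D$. This identifies $\bar\gamma(2)$.

(3) Let $k(t,x)$ be bounded with compact support. By the Feynman--Kac formula, shifting $\dot w$ by $k$ multiplies \eqref{Y} by a factor between $\exp(\pm\lambda_nT\|k\|_\infty)$. These bounds tend to $1$. The Cameron--Martin formula now gives
\[
\E\Big[e^{-Y_n}\exp\Big(\int k\,\d w-\tfrac12\|k\|_2^2\Big)\Big]-\E e^{-Y_n}\to0.
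\]
Such exponentials span a dense subspace of the square-integrable functions of $\dot w$, and independence follows.

(4) By monotonicity we may take $u_0\equiv1$. It suffices to show that $u(t,p_\epsilon)\to0$ in probability as $\epsilon\downarrow0$. Indeed, $u(t)$ is stationary in space. If $v$ is the density of its absolutely continuous part on a bounded interval, then $p_\epsilon*u(t)\ge p_\epsilon*v\to v$ in $L^1$, which forces $v=0$.

The variable $u(t,p_\epsilon)$ is the limit in law of $Y:=Z^n_{\epsilon,\epsilon+t}(p^n_\epsilon,1)$. We drop the index $n$ and construct a statistic that separates $\P$ from $\tilde\P:=Y\cdot\P$. Consider those $t_j=4^{-j}$ with $2\epsilon\le t_j\le1\wedge(t/2)$. Let $Y_j:=Z_{t_j,2t_j}(p_{t_j},1)$, which is the conditional mean of $Y$ given the noise in $[t_j,2t_j]$. Put $v_j:=\Var\,Y_j$ and $\bar v:=\sum v_j$.

The change of units \eqref{units} with $\Psi(\kappa)=\beta=1/t_j$ produces a normalized pair, with function $D^{(j)}$. In those units $v_j=\int_0^1\bar U(s)\|p_{2-s}\|_2^2\,\d s$. Lemmas \ref{lem:two}(a) and \ref{lem:three}(c) give
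\[
\frac c{D^{(j)}(2)}\le v_j\le\frac C{D^{(j)}(2)}\le C,\qquad\E(Y_j-1)^3\le Cv_j.
\]
The variance bounds also hold with the initial density $p_{t_j/2}$. Since $D^{(j)}(8)-D^{(j)}(2)\le C$, we have $\ln[D(2/t_{j+1})/D(2/t_j)]\le Cv_j$. This telescopes, and \eqref{Dren} is unbounded. Hence $\bar v\to\infty$ as $n\to\infty$ and then $\epsilon\downarrow0$.

Let $\zeta_j:=Y_j\wedge R-\E(Y_j\wedge R)$ and $S:=\sum\zeta_j$. Because $Y_j\ge0$,
\[
v_j-\tilde\E\zeta_j=\E\left[(Y_j-1)(Y_j-R)^+\right]\le\frac{\E(Y_j-1)^3+v_j}{R-1}.
\]
Fix $R$ so that this is at most $v_j/2$. Then $\E S=0$, $\Var\,S\le\bar v$ and $\tilde\E S\ge\bar v/2$. Also, $\tilde\E\zeta_j^2=\E[Y_j\zeta_j^2]\le(1+R)v_j$.

Write $Y$ as an integral over positions $x_j$ at the times $t_j/2$. This extends $\tilde\P$ to a joint law of the noise and the $x_j$, under which $(x_j)$ is distributed as $(X_{t_j/2})$. Given the noise and the positions up to time $t_j/2$, the conditional mean of $\zeta_j$ is $b_j(x_j)$, where
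\[
b_j(x):=\E\left[\zeta_j\,Z_{t_j,2t_j}\big(p_{t_j/2}(\cdot-x),1\big)\right].
\]
The Cauchy--Schwarz inequality gives $|b_j|\le Cv_j$. The differences $\zeta_j-b_j(x_j)$ are orthogonal, so their sum has variance at most $C\bar v$.

The covariance of $b_i(x_i)$ and $b_j(x_j)$ is at most $Cv_iv_j\eta_{|i-j|}$, where $\eta_0=1$ and
\[
\eta_l:=\sup\E\big\|p_{1/2-r}(\cdot-X_r)-p_{1/2}\big\|_1,\qquad r=4^{-l}/2.
\]
The supremum is over normalized exponents, and $\eta_l\to0$ by compactness. Thus the variance of $S$ under $\tilde\P$ is $o(\bar v^2)$. Chebyshev's inequality now yields
\[
\E(Y\wedge1)\le\P\{S>\bar v/4\}+\tilde\P\{S\le\bar v/4\}\to0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fixed}]
By \eqref{units}, the rescaled solution has exponent $\Psi_R(\xi)=|\xi|^\alpha+R^{\alpha-\rho}|\xi|^\rho\in\fS_\alpha$, and its function \eqref{D} is
\[
\vartheta+\frac1{2\pi}\int\left(\frac1{2\Psi_R(\xi)}-\frac1{\beta+2\Psi_R(\xi)}\right)\d\xi.
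\]
This converges to the function $D$ of $u^\vartheta$, so Theorem \ref{th:main} applies. Likewise, \eqref{units} turns any sequence that approximates $u^\vartheta$ into one that approximates $u^{R^{1-\alpha}\vartheta}$. The scaling relation follows from the uniqueness of the limit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:efimov}]
Fix any $\beta$ with $D(\beta)>0$. Then $\bar\gamma_n(2)\le\beta$ for large $n$. The tail estimate for \eqref{Uhat} remains valid with $a=\alpha$, so $D^n_\beta$ converges locally uniformly. Its limit satisfies
\[
2\pi D_\beta(\xi)\sim|\xi|^{1-\alpha}\int\left(\frac1{2|k|^\alpha}-\frac1{1+|k|^\alpha+|1+k|^\alpha}\right)\d k\qquad(|\xi|\to\infty).
\]
Let $\phi(\xi)=|\xi|^{\alpha/2-1}\mathbf 1_{\{R<|\xi|<NR\}}$. By homogeneity,
\[
\lim_{R\to\infty}2\pi\int\phi\,(D_\beta\phi-2K_\beta\phi)\,\d\xi=2J(\alpha)\ln N+O(1).
\]
Since $J(\alpha)<0$, we can fix $N$ and $R$ so that the integral is negative. It remains negative for the $n$th pair when $n$ is large.

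For such $n$, the compression of $\sA_\beta$ to the support of $\phi$ is self-adjoint in $L^2(D_\beta\,\d\xi)$, has a positive kernel, and satisfies $(\phi,\sA_\beta\phi)>(\phi,\phi)$. Hence $(\phi,\sA_\beta^{2r}\phi)\ge(\phi,\phi)$ for all $r$. Both $\sA_\beta\delta_0$ and $F_\beta\Gamma_1$ are bounded below on that support. By \eqref{Chat},
\[
\int_0^\infty e^{-\beta t}\,\E\left[u_n(t,\varphi_0)^3\right]\d t\ge\langle\Gamma_1,\tilde\sC_\beta1\rangle=\infty.
\]
Thus $\bar\gamma_n(3)\ge\beta$, and $\beta$ can be arbitrarily large.
\end{proof}

\appendix
\section{Regularity}\label{sec:reg}

\begin{lemma}\label{lem:tight}
For fixed $u_0$, the solutions of \eqref{heat} for all normalized pairs form a tight family of continuous measure-valued processes.
\end{lemma}

\begin{proof}
It suffices to treat $N_t:=u(t,\varphi)$ on $[0,T]$, for nonnegative $\varphi\in C_c^\infty(\R)$. This is a continuous semimartingale. By \eqref{gauss}, it is at most a constant times the positive martingale $u(t,p_{T+1-t}*\varphi_0)$. So $\P\{\sup_{t\le T}N_t>R\}\le C/R$.

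Apply Lemma \ref{lem:block} to $Y=N_{t+\tau}$ and $I=[t,t+\tau]$. Its proof shows that the constants depend only on $T$, $u_0$ and $\varphi$. Here $M=u(t,p_\tau*\varphi)$. The L\'evy--Khintchine formula shows that $\sL\varphi$ is bounded in $L^1\cap L^2$, uniformly over normalized pairs. Hence Lemma \ref{lem:two}(b) gives $\E(M-N_t)^2\le C\tau^2$. With $\eta=\delta/8$, this and \eqref{block2} imply that
\[
\P\left\{|N_{t+\tau}-N_t|>2\tau^\eta,\ N_t\le R\right\}\le C\tau^{2-2\eta}+Ce^R\tau^{1+\delta/2}.
\]
Sum over all dyadic subintervals of $[0,T]$ of length at most $\tau_0$. Outside an event of probability $C/R+Ce^R\tau_0^{\delta/2}$, the increment of $N$ over each such interval of length $\tau$ is at most $2\tau^\eta$. Chaining then gives $|N_t-N_s|\le C|t-s|^\eta$ whenever $|t-s|\le\tau_0$. Choose $R$ large and then $\tau_0$ small, and apply the Arzel\`a--Ascoli theorem.
\end{proof}

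\end{document}
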